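\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\br}{\mathbf r}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{cor}[Th]{Corollary}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{propo}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[Th]{Remark}
\numberwithin{equation}{section}

\title{Bulk delocalization for heavy tailed band matrices}
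\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N\times N$ cyclic band matrices with band-width $W$ whose entries have only $2+\epsilon$ moments. We prove that all bulk eigenvectors are spread over at least $\min(N,W^2)$ coordinates, up to logarithmic factors. For $W=N^\mu$ and tails in $x^{-\alpha}$, the bulk is therefore completely delocalized whenever $\mu>1/2$ and $\alpha>2$, even when the extreme eigenvectors live on two coordinates. In dimensions $d\ge2$, a polylogarithmic band-width suffices. Both statements come from one criterion, which involves the variance profile through the Green function of the associated random walk. When $\alpha>2(1+\mu^{-1})$, we also show that no eigenvector, at the edge or elsewhere, puts a positive fraction of its mass on $N^c$ coordinates with $c<\mu$.
\end{abstract}
\maketitle

\section*{Introduction}

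Consider a Hermitian random matrix with $W=N^\mu$ non zero entries per row, independent and with tails in $x^{-\alpha}$. Benaych-Georges and P\'ech\'e \cite{BP} showed that its extreme eigenvalues undergo a transition at $\alpha=2(1+\mu^{-1})$. Below this value they are created by the largest entries, and their eigenvectors are carried by two coordinates. Above it they stick to the semicircle law, and an eigenvector whose eigenvalue is large enough cannot have more than half of its mass on $N^c$ arbitrary coordinates, provided that
\[
c<\frac25\,\mu\,\frac{\alpha-2}{\alpha-1}.
\]
Han \cite{Han} treated the outliers in the critical case, and \cite{BP2} contains a related eigenvector bound for lighter tails.

For band matrices, the prediction of Fyodorov and Mirlin \cite{FM} is much stronger: the localization length in the bulk should be $\min(N,W^2)$. For light tails this is now understood.
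\begin{itemize}
\item[--] Yau and Yin \cite{YY} proved complete delocalization for a Gaussian model when $W\ge N^{1/2+\epsilon}$. Erd\H os and Riabov \cite{ER} extended it to general one-dimensional profiles and to entries with all moments bounded. See \cite{GR} for the critical window of the Gaussian model and \cite{FYY} for Gaussian power-law profiles.
\item[--] In dimensions $d\ge2$, Gaussian band matrices are delocalized for band-widths $N^\epsilon$ \cite{D2,D3}. For $d=2$, Lai and Yang \cite{LY} reached $(\log N)^{1+\epsilon}$, and they mention polylogarithmic band-widths for $d\ge3$ as future work.
\item[--] Drogin \cite{Dr} proved localization at the scale $W^2$ for real block tridiagonal matrices whose entries have a smooth density and four moments.
\end{itemize}
With only $2+\epsilon$ moments, complete bulk delocalization was, to our knowledge, known only for mean-field matrices, by a theorem of Aggarwal \cite{Ag}.

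In this article we prove the delocalization half of the Fyodorov--Mirlin prediction for every $\alpha>2$. The threshold $2(1+\mu^{-1})$ thus plays no role in the bulk. The theorem holds for general doubly stochastic variance profiles, hence in every dimension, and it loses only logarithms. Its proof does not use the works above.

The idea is as follows. We resample the entries one at a time, which preserves the law of the matrix, while the spectral parameter moves towards the real axis. We view the squared resolvent entries $|G_{ab}|^2$ as the conductances of a bipartite network, and we show that the energy of a certain current in this network is almost a supermartingale. We never need to compute a deterministic approximation of $|G_{ab}|^2$. For this reason the poor accuracy of the local law for heavy tails does no harm.

Several ingredients are borrowed. Moving the spectral parameter along characteristics is the method of \cite{SW,YY,ER}, and a flow with discrete randomness is used for Erd\H os--R\'enyi graphs in \cite{HK}. The cancellation forced by the Ward identity, which our Dirichlet form encodes, is central in \cite{YY}. That two resolvents suffice to close the estimates was shown for Gaussian models in \cite{FYY,LY}. Conditioning on the positions of the large entries comes from \cite{Ag}, the Schur complement step follows \cite{EKYY}, and our comparison of random Dirichlet forms is the sampling argument of \cite{SS}.

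The results are stated in Section \ref{s1}. Section \ref{s2} isolates the large entries, Section \ref{s3} proves the main theorem, and Section \ref{s4} proves the two other statements. The appendix records the concentration inequalities that we use.

\medskip
\noindent{\bf Notation.} An event holds \emph{with overwhelming probability} (w.o.p.) if, for each $D$, its probability is at least $1-N^{-D}$ for large $N$. We put $\ell=(\log N)^2$. We write $a\prec b$ if $|a|\le(\log N)^{C'}b$ for large $N$, with $C'$ an absolute constant. The symbol $\|\cdot\|$ is the $\ell^2$ or operator norm, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. In a product of matrices, a vector stands for the corresponding diagonal matrix. Finally $z=E+\mathrm i\eta$, and $m=m(z)$ is the Stieltjes transform of the semicircle law, so that $m=-1/(z+m)$.

\section{The results}\label{s1}

Let $H=[h_{ij}]_{i,j=1}^N$ be real symmetric or complex Hermitian, with centered entries that are independent up to symmetry. Put $s_{ij}=\E|h_{ij}|^2$ and $S=[s_{ij}]$, and assume that $\sum_js_{ij}=1$ for all $i$. Let $G=(H-z)^{-1}$. The geometry enters through the Green function of the random walk $S$:
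\[
K(\eta):=\max_{x,y}\sum_{n\ge1}(1+\eta)^{-n}(S^n)_{xy}=\max_{x,y}\big(S(1+\eta-S)^{-1}\big)_{xy}.
\]

\begin{Th}[Bulk]\label{main}
There is an absolute constant $A$ with the following property. Fix $\kappa\in(0,1)$. Let $0<\eps\le(\log N)^{-A}$ and $\eta_*\in(0,1]$, both allowed to depend on $N$, and suppose that
\begin{itemize}
\item[i)] all eigenvalues of $S$ are at least $-1+\kappa$;
\item[ii)] $\E\big[|h_{ij}|^2\one_{|h_{ij}|>\eps}\big]\le\eps^4s_{ij}$ for all $i,j$;
\item[iii)] $K(\eta_*)\le\eps^2$.
\end{itemize}
Then there is $C=C(\kappa)$ such that w.o.p., for all $|E|\le2-\kappa$ and $\eta\in[\eta_*,1]$,
\[
\max_{a,b}|G_{ab}(z)|\le C,\qquad \big|N^{-1}\Tr G(z)-m(z)\big|\le C\eps^{1/10}.
\]
In particular, w.o.p., every unit eigenvector $\mathbf v$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\|\mathbf v\|_\infty^2\le C\eta_*$.
\end{Th}

A \emph{cyclic band matrix} in dimension $d$ is indexed by $(\mathbb Z/n\mathbb Z)^d$, with $N=n^d$. Its entries are $h_{ij}=W^{-1/2}a_{ij}\one_{|i-j|_\infty\le k}$, where $W=(2k+1)^d\le N$ and the $a_{ij}$ are centered with variance one.

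\begin{cor}[Band matrices]\label{band}
Let $H$ be a cyclic band matrix with $\sup\E|a_{ij}|^p<\infty$ for some $p>2$. There is $A'=A'(p)$ such that, if $W\ge(\log N)^{A'}$, then for each fixed $\kappa>0$, w.o.p., all unit eigenvectors with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfy
\[
\|\mathbf v\|_\infty^2\le\frac{(\log N)^{A'}}{\min(N,W^2)}\quad(d=1),\qquad\qquad
\|\mathbf v\|_\infty^2\le\frac{(\log N)^{A'}}{N}\quad(d\ge2).
\]
\end{cor}

\begin{rmk}
Tails in $x^{-\alpha}$ are covered for every $\alpha>2$, without any symmetry assumption. For $d=1$, $\mu>1/2$ and $2<\alpha<2(1+\mu^{-1})$, a completely delocalized bulk thus coexists with the two-coordinate eigenvectors of \cite{BP}. The length $W^2$ matches the upper bound that \cite{Dr} proves for block tridiagonal matrices. For an arbitrary $W$-regular pattern satisfying i), the bound $K(\eta)\le1/(W\eta)$ gives $\|\mathbf v\|_\infty^2\le(\log N)^{A'}/W$. Block diagonal patterns show that this is optimal up to the logarithm.
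\end{rmk}

The next result includes the edges and allows arbitrary patterns, as in \cite{BP}.

\begin{Th}[Whole spectrum, supercritical case]\label{whole}
Let $\mu\in(0,1]$ and $W\sim N^\mu$. Let $h_{ij}=W^{-1/2}a_{ij}$ on the edges of a graph with degrees at most $W$ (loops allowed), and $h_{ij}=0$ elsewhere. Suppose that the $a_{ij}$ are symmetrically distributed with variance one, and that $\sup\E|a_{ij}|^p<\infty$ for some $p>2(1+\mu^{-1})$. Fix $c<\mu$. Then, in probability:
\begin{itemize}
\item[a)] $\max_{|I|\le N^c}\|H_{II}\|\to0$, where $H_{II}$ is the principal submatrix indexed by $I$;
\item[b)] if all degrees equal $W$, then $\max_{\mathbf v}\max_{|I|\le N^c}\sum_{i\in I}|v_i|^2\to0$, where $\mathbf v$ runs over all unit eigenvectors.
\end{itemize}
\end{Th}

\begin{rmk}
Part a) extends the submatrix estimate behind the eigenvector theorem of \cite{BP} to all $c<\mu$. Part b) also removes the restrictions on the eigenvalue and on the mass. Its range of $c$ is optimal, again by block diagonal patterns. Some regularity is needed in b) and in Theorem \ref{main}: an isolated star with $W$ leaves has an eigenvector with eigenvalue close to $1$ and half of its mass at the center.
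\end{rmk}

\begin{rmk}
We do not determine the true localization length at the edge of a band matrix, where light tails give a transition at $\mu=5/6$ \cite{So}. We do not treat $\alpha\le2$, and we prove no upper bound on the localization length.
\end{rmk}

\section{A preliminary result: conditioning on the large entries}\label{s2}

In Sections \ref{s2} and \ref{s3} we assume i)--iii), the constants $C$ depend only on $\kappa$, and $N$ is large. Put
\[
\de:=\eps^{1/10}.
\]
We take $A$ so large that the powers of $\log N$ hidden in $\prec$ are $o(\de^{-1/100})$. By iii), $s_{ij}\le2\eps^2$. Since $K(\eta)\ge1/(N\eta)$, we also have $\eta_*\ge1/N$.

For $u\in\R^N$ let $\cD(u)=\langle u,(1+\eta_*-S)u\rangle$. We have $(1+\eta_*)(1+\eta_*-S)^{-1}=1+S(1+\eta_*-S)^{-1}$, so iii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{dual}
\langle\xi,u\rangle^2\le(\|\xi\|^2+\eps^2\|\xi\|_1^2)\,\cD(u)\qquad(\xi,u\in\R^N).
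\end{equation}
In particular $u_i^2\le2\cD(u)$ and $(Su)_i^2\le3\eps^2\cD(u)$. For a pair $\bu=(u,u')$ let
\[
\cE(\bu)=\sum_{i,j}s_{ij}(u'_i-u_j)^2,\qquad \cE_*(\bu)=\cE(\bu)+\eta_*\|\bu\|^2.
\]
Since $2\cE(\bu)=\langle u+u',(1-S)(u+u')\rangle+\langle u-u',(1+S)(u-u')\rangle$, i) gives
\begin{equation}\label{gap}
\cD(u)+\cD(u')+\|u-u'\|^2\le C\cE_*(\bu).
\end{equation}

\subsection{Clusters}
Call $h_{ij}$ \emph{large} if $|h_{ij}|>\eps$. By ii), this has probability at most $\eps^2s_{ij}$. Let $\cB$ be the set of indices whose row contains a large entry, and let $\cG$ be its complement. The \emph{clusters} are the connected components of the graph of large entries, so each point of $\cG$ is a cluster. Put $\Gamma_b(u)=\sum_as_{ba}(u_a-(Su)_b)^2$.

\begin{lem}\label{clusters}
W.o.p.\ all clusters have at most $\ell$ elements, $\max_i\sum_{b\in\cB}s_{ib}\le\eps$, and $\sum_{b\in\cB}\Gamma_b\le\eps\cD$ as quadratic forms.
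\end{lem}

\begin{proof}
There are at most $4^k$ rooted plane trees with $k$ edges. Hence a tree made of $k$ large entries exists with probability at most $N(4\eps^2)^k$, which proves the first claim.

Next, $\sum_b\Gamma_b\le2\cD$. Since $\|u-Su\|^2\le2\cD(u)$, we also have
\[
\Gamma_b(u)\le\sum_as_{ba}u_a^2\le4\eps^2\|u-Su\|^2+2\|Su\|_\infty^2\le C\eps^2\cD(u).
\]
Now $\sum_{b\in\cB}\Gamma_b\le\sum_{i\le j}\one_{|h_{ij}|>\eps}(\Gamma_i+\Gamma_j)$. The terms on the right are independent, and each of them, as well as the mean of their sum, is at most $C\eps^2\cD$. By \eqref{chernoff}, applied in the scalar product $\cD$, the sum is w.o.p.\ at most $C\ell\eps^2\cD$. The second claim is proved in the same way, with the number $s_{ib}$ in place of $\Gamma_b$.
\end{proof}

Write $H=B+V$, where $B$ is the block diagonal part of $H$ with respect to the clusters. \emph{From now on we condition on $B$ and on the positions of the large entries, and we assume the conclusions of Lemma \ref{clusters}.} An \emph{edge} is a pair $e=\{i,j\}$ of points in different clusters. The entries of $V$ on the edges are independent, and ii) gives
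\[
|v_{ij}|\le\eps,\qquad|\E v_{ij}|\le\eps s_{ij},\qquad\E|v_{ij}|^2=(1+O(\eps))s_{ij}.
\]
The entries of $B$ may be arbitrarily large, but $|B_{aa}|\le\eps$ for $a\in\cG$.

Our test functions will be harmonic on $\cB$. Let
\[
\cF=\{u\in\R^N: u_b=(Su)_b\text{ for all }b\in\cB\}.
\]
A vector of $\cF^\perp$ has the form $y-Sy$ with $y$ supported on $\cB$. By Lemma \ref{clusters} and Schur's test, $\|Sy\|_p\le\sqrt\eps\|y\|_p$ for $p=2,\infty$. Therefore
\begin{equation}\label{perp}
\|\one_\cG\xi\|_p\le\de\|\xi\|_p\qquad(\xi\in\cF^\perp,\ p=2,\infty).
\end{equation}

Let $V'$ be an independent copy of $V$, and let $\E'$ be the expectation over $V'$. Put $U_{ij}=\E'|v'_{ij}-v_{ij}|^2$. This vanishes off the edges, and on an edge it equals $|v_{ij}|^2+(1+O(\eps))s_{ij}$.

\begin{lem}\label{U}
W.o.p.\ we have $\sum_jU_{ij}=2+O(\de^2)$ and $\sum_{j\in\cB}U_{ij}\le\de^2$ for all $i$. Moreover, w.o.p., for all $\bu\in\cF^2$,
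\begin{gather}
\sum_{i,j}U_{ij}(u_i'-u_j)^2\le C\cE_*(\bu),\qquad
\sum_{(i,j)\notin\cG^2}(U_{ij}+s_{ij})(u_i'-u_j)^2\le C\de^2\cE_*(\bu),\label{U1}\\
\sum_{(i,j)\in\cG^2}U_{ij}(u_i'-u_j)^2\ge\tfrac12\cE(\bu)-C\de^2\cE_*(\bu).\label{U2}
\end{gather}
\end{lem}

\begin{proof}
The row sums are controlled by \eqref{freedman}. For $u\in\cF$, we have $\sum_{i\in\cB}\sum_js_{ij}(u_i-u_j)^2=\sum_{b\in\cB}\Gamma_b(u)\le\eps\cD(u)$. The forms $|v_{ij}|^2(u_i-u_j)^2$ are independent and bounded by $8\eps^2\cD(u)$. Thus \eqref{chernoff}, applied on $\cF$, gives
\[
\sum_{i,j}U_{ij}(u_i-u_j)^2\le C\cD(u),\qquad\sum_{i\in\cB}\sum_jU_{ij}(u_i-u_j)^2\le C\eps\cD(u).
\]
To get \eqref{U1}, use \eqref{gap} and $(u_i'-u_j)^2\le2(u_i-u_j)^2+2(u_i'-u_i)^2$. When $i\in\cB$, use instead the mirror inequality with $u'_j$ as the intermediate value. Finally \eqref{U2} follows from \eqref{U1}, because $U_{ij}\ge s_{ij}/2$ for distinct $i,j\in\cG$, and the diagonal terms of $\cE$ sum to at most $2\eps^2\|u-u'\|^2$.
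\end{proof}

\subsection{A conditional local law}
For $\theta\in[1,2]$, $|E|\le2-\kappa$ and $N^{-1}\le\eta\le2/\de$, put
\[
G=(\theta B+V-z)^{-1},\qquad M=(\theta B-z-m)^{-1},\qquad X_{ab}=|G_{ab}|^2,\qquad L=SXS.
\]
The matrix $M$ is block diagonal, $\|M\|\le1/\im(z+m)\le C$, and $M_{aa}=m+O(\eps)$ for $a\in\cG$. Let $G^{(I)}$ be the resolvent of the minor obtained by deleting the rows and columns in $I$. Let $\Lambda$ be the maximum of $|G^{(I)}_{ab}-M_{ab}|$ over all $a,b\notin I$ and all unions $I$ of zero, one or two clusters.

\begin{lem}\label{static}
W.o.p., simultaneously for all such $(\theta,z)$,
\[
\Lambda\le2\de\ \text{ and }\ \max_{x,y}L_{xy}\le\de^{19/9}\quad\Longrightarrow\quad\Lambda\le\de/2.
\]
On this event, $\Lambda\le\de/2$ whenever $\eta\ge\de^2$.
\end{lem}

\begin{proof}
All quantities are Lipschitz in $(\theta,z)$, with constants polynomial in $N$. For $\theta$, this follows from $\theta GBG=G+zG^2-GVG$. It is therefore enough to fix $(\theta,z)$ and to prove $\Lambda\prec\zeta:=\de^{19/18}$ under the hypotheses weakened by a factor $2$.

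Let $I$ be a union of one or two clusters, and put $Y=G^{(I)}$ and $h=V_{I^cI}$. These two matrices are independent, and
\[
G_{II}^{-1}=\theta B_{II}+V_{II}-z-h^*Yh,\qquad G_{I^cI^c}=Y+YhG_{II}h^*Y.
\]
Condition on $Y$, and assume that its entries are within $4\de$ of those of $M$. By \eqref{freedman}, w.o.p.,
\begin{equation}\label{lin}
(Yh)_{ka}\prec\Big(\sum_ls_{al}|Y_{kl}|^2\Big)^{1/2}+\eps\prec\de,
\end{equation}
and similarly for $h^*Y$. As $|I|\le2\ell$, the entries of $G_{I^cI^c}-Y$ are $\prec\de^2$.

Now apply \eqref{freedman} a second time, to the outer sum in $(h^*Yh)_{ab}=\sum_{k,l}v_{ak}Y_{kl}v_{lb}$. If $a\ne b$, the two columns of $h$ are independent. If $a=b$, the sums over $l<k$ and over $l>k$ are martingales up to a drift $\prec\eps$, and their inner sums obey \eqref{lin}. The terms $k=l$ form a sum of independent variables. We obtain
\[
(h^*Yh)_{ab}-\one_{a=b}\sum_ks_{ak}G_{kk}\prec\Big(\sum_{k,l}s_{ak}s_{bl}|Y_{kl}|^2\Big)^{1/2}+\de^2\prec\zeta.
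\]
Put $x_a=\sum_ks_{ak}G_{kk}-m$, which is $O(\de)$. Inverting the first Schur formula gives
\begin{equation}\label{block}
\|G_{II}-(M+M\operatorname{diag}(x)M)_{II}\|\prec\zeta.
\end{equation}
In particular $G_{aa}-m-m^2x_a\prec\zeta$ for $a\in\cG$. Averaging with $S$ and using Lemma \ref{clusters}, we get $\|(1-m^2S)x\|_\infty\prec\zeta$.

We have $|m|\le1$ and $|1-m^2|\ge1/C$. Together with i), this shows that $P=(1+m^2S)/2$ satisfies $\|P\|\le1-1/C$. It is also a contraction of $\ell^\infty$, so the $\ell^\infty$ operator norm of $P^n$ is at most $\min(1,\sqrt N(1-1/C)^n)$. Hence $(1-m^2S)^{-1}=\frac12\sum_nP^n$ has $\ell^\infty$ operator norm at most $C\log N$. Thus $\|x\|_\infty\prec\zeta$, and \eqref{block} yields $\Lambda\prec\zeta$.

For the last claim, note that $L_{xy}\le2\eps^2\eta^{-2}\le\de^3$ when $\eta\ge\de^2$, and that $\Lambda\le\de$ at $\eta=2/\de$. The claim follows by continuity in $\eta$.
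\end{proof}

We denote by $\Omega$ the set of matrices $V$ for which the conclusions of Lemmas \ref{U} and \ref{static} hold.

\section{Proof of Theorem \ref{main}}\label{s3}

Fix $|E|\le2-\kappa$. We shall prove that $\Lambda\le\de/2$ w.o.p.\ at $\theta=1$ and $z=E+\mathrm i\eta_*$. By Lemma \ref{static} we may assume that $\eta_*<\de^2$.

\subsection{The dynamics and the energy functional}
Give each edge an independent Poisson clock of rate one, and resample its entry when the clock rings. This defines a stationary process $V_t$. Write $m_0=m(E+\mathrm i0)=-E/2+\mathrm i\rho$, and set
\[
\eta=\eta_t=\de^2-2\rho t,\qquad z_t=E+\mathrm i\eta_t,\qquad\theta_t=e^{t_*-t},\qquad0\le t\le t_*:=\frac{\de^2-\eta_*}{2\rho}.
\]
All quantities are now evaluated at $(\theta_t,z_t,V_t)$. At time $t_*$, the matrix $\theta B+V$ has the conditional law of $H$.

Let $\nabla_eF$ be the change in a function $F(t,V)$ when the edge $e$ is resampled, and put
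\[
\cA F=\partial_tF+\sum_e\E'\nabla_eF,\qquad\cQ F=\sum_e\E'(\nabla_eF)^2.
\]
Then $F-\int\cA F\,dt$ is a martingale with predictable quadratic variation $\int\cQ F\,dt$.

For $\bu=(u,u')\in\cF^2$ and a matrix $Y$, put $D_\bu Y=uY-Yu'$. With $c_0=\rho^2/200$, define
\[
\Pi(\bu)=\frac{c_0}\eta\cE(\bu)+\frac{\de\eta_*}{\eta^2}\|\bu\|^2,\qquad
\cN(\bu)^2=\|D_\bu G\|_\HS^2+\Pi(\bu).
\]
Here $\|D_\bu G\|_\HS^2=\sum_{a,b}X_{ab}(u_a-u'_b)^2$ is the Dirichlet form of the network with conductances $X_{ab}$. Since $\eta\le\de$, we have
\begin{equation}\label{EN}
\cE_*(\bu)\le C\eta\,\cN(\bu)^2.
\end{equation}
For an index $x$, let $g$ be the $x$th row of $S$, let $T=X^{\mathsf T}g$, and define
\[
\Phi_x=\max_{\bu\in\cF^2}\big\{2\langle T,u'\rangle-\cN(\bu)^2\big\}=\max_{\bu\in\cF^2\setminus\{0\}}\frac{\langle T,u'\rangle^2}{\cN(\bu)^2}.
\]

\begin{propo}\label{key}
Suppose that $V\in\Omega$, $\Lambda\le\de$ and $\max_x\Phi_x\le\de^{9/4}$. Then, for all $x,y$,
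\[
\cA\Phi_x\le C\de^{5/2}/\eta,\qquad\cA L_{xy}\le C\de^{17/8}/\eta.
\]
Moreover $F=\Phi_x$ and $F=L_{xy}$ satisfy $|\nabla_eF|\le C\eps$ and $\cQ F\le C\de^5/\eta$.
\end{propo}

Let us deduce the theorem before proving the proposition. By stationarity, $V_t$ leaves $\Omega$ before time $t_*$ with probability at most $(1+N^2)\mathbb P(\Omega^c)$. So w.o.p.\ it stays in $\Omega$.

At time $0$ we have $\Lambda\le\de/2$ and $L_{xy}\le\de^3$. Also $\|T\|_1\le\eta^{-2}$ and $\|T\|_\infty\le2\eps^2\eta^{-2}$, so \eqref{dual}, \eqref{gap} and \eqref{EN} give $\Phi_x\le C\eps^2\eta^{-3}\le\de^3$.

Let $\tau$ be the infimum of the times at which a hypothesis of Proposition \ref{key} fails, with $\tau=t_*$ if there is no such time. We have $\int_0^{t_*}dt/\eta_t\le C\log N$. The proposition and \eqref{freedman} therefore show that w.o.p., at time $\tau$,
\[
\max_x\Phi_x\prec\de^{5/2},\qquad\max_{x,y}L_{xy}\prec\de^{17/8}.
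\]
A jump changes $\Lambda$ by $O(\eps)$, so $\Lambda\le2\de$ at time $\tau$. Since $17/8-19/9>1/100$, Lemma \ref{static} improves this to $\Lambda\le\de/2$. By right continuity we must have $\tau=t_*$, which proves our claim.

As $K$ is decreasing, the claim also holds with any $\eta\in[\eta_*,1]$ in place of $\eta_*$. A union bound over a polynomial net gives $\Lambda\le\de$ on the whole domain. The two resolvent bounds follow, because $\|M\|\le C$, $M_{aa}=m+O(\eps)$ on $\cG$, and $|\cB|\le\eps N$. Finally, an eigenvector with eigenvalue $\lambda$ satisfies $|v_a|^2\le\eta_*\im G_{aa}(\lambda+\mathrm i\eta_*)$. \qed

\medskip
The rest of this section proves Proposition \ref{key}, and we assume its hypotheses throughout.

\subsection{Resolvent estimates}
We use the Ward identity $GG^*=G^*G=(G-G^*)/(2\mathrm i\eta)$. It shows that the row and column sums of $X$ both equal $w_a:=\im G_{aa}/\eta$. The entries of $G$ between different clusters are at most $\de$, and its diagonal blocks have norm at most $C$. By Lemmas \ref{clusters} and \ref{U},
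\begin{equation}\label{w}
\begin{gathered}
w_a\le C/\eta,\qquad\eta w_a=\rho+O(\de)\ \ (a\in\cG),\qquad\sum_jU_{ij}G_{jj}=2m_0+O(\de),\\
\eta(Sw)_i=\rho+O(\de),\qquad\eta(Uw)_i=2\rho+O(\de).
\end{gathered}
\end{equation}
Put $\hat U=U+\eps\,\mathrm{Id}$. Let $p,p'$ be rows of $S$ or of $\hat U$, so that $\|p\|_1\le C$ and $\|p\|_\infty\le\de^2$. Then
\begin{equation}\label{p}
\|Xp\|_\infty+\|X^{\mathsf T}p\|_\infty\le C\de^2,\quad\|\sqrt pG\sqrt{p'}\|_\HS\le C\de,\quad\|\sqrt pG\|_\HS^2\le\frac C\eta,\quad\|\sqrt pG\|^2\le\frac{C\de}\eta,
\end{equation}
and the same holds for $G^*$. The last bound follows from the second one and the Ward identity. It implies that, for every matrix $Y$,
\begin{equation}\label{GY}
\sum_{i,j}\hat U_{ij}|(GY)_{ij}|^2\le\frac{C\de}\eta\|Y\|_\HS^2,
\end{equation}
and likewise for $YG$, $G^*Y$ and $YG^*$. We also get
\begin{equation}\label{T}
\|T\|_1\le C/\eta,\qquad\|T\|^2\le C\de^2/\eta,\qquad\|G^*gG\|_\HS=\|\sqrt gGG^*\sqrt g\|_\HS\le C\de/\eta.
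\end{equation}

Resampling $e$ adds to $V$ a Hermitian matrix $\Delta=\Delta_e$, supported on the two entries of $e$, with $\|\Delta\|\le2\eps$. Thus
\[
J:=\nabla_eG=G\Xi G=\sum_{i,j\in e}\Xi_{ij}R_{ij},\qquad R_{ij}:=G\mathbf e_i\mathbf e_j^{\mathsf T}G,\qquad\Xi:=-(1+\Delta G)^{-1}\Delta.
\]
The matrix $\Xi$ is supported on $e\times e$ and equals $-\Delta+\Delta G\Delta+O(\|\Delta\|^3)$. In particular
\begin{equation}\label{Xi}
\sum_e\E'|\Xi_{ij}|^2\le C\hat U_{ij}.
\end{equation}
We have $\sum_e\E'(-\Delta)=V-\E V$. The matrix $\sum_e\E'\Delta G\Delta$ has diagonal entries $\sum_jU_{ij}G_{jj}$ and off-diagonal entries $O(\de U_{ij})$. Moreover $\partial_tG=G(\theta B-2\mathrm i\rho)G$. We add these contributions and use $2m_0-2\mathrm i\rho=-E$ and $G(\theta B+V-E)G=G+\mathrm i\eta G^2$. This gives
\begin{equation}\label{drift}
\cA G=G+G\sigma G,\qquad|\sigma_{ij}|\le C\de(U_{ij}+\one_{i=j}),\qquad\|\sigma\|\le C\de.
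\end{equation}

\subsection{Regularity of the test functions}

\begin{lem}\label{split}
Let $\bu\in\cF^2$ and $\cN=\cN(\bu)$. Each of $u,u'$ can be written $\xi+\zeta$, with $\|\xi\|\le C\sqrt\eta\,\cN$ and $\|\zeta\|_\infty\le C\eta\de\cN$. Consequently
\begin{equation}\label{cons}
\big\|(X+X^{\mathsf T})(|u|+|u'|)\big\|_\infty\le C\de\cN,\qquad\|D_\bu J\|_\HS\le C\|\Delta\|\cN.
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta_x=(SXu')_x/(Sw)_x$. By the definition of $\Phi_x$, we have $|(SXu')_x|\le\de\cN$, so $\zeta$ obeys the required bound. Jensen's inequality gives
\[
\|u-\zeta\|^2\le C\eta\sum_{x,a,b}s_{xa}X_{ab}(u_x-u_b')^2\le C\cD(u)+C\eta\|D_\bu G\|_\HS^2.
\]
By \eqref{gap} and \eqref{EN}, this quantity and $\|u-u'\|^2$ are at most $C\eta\cN^2$. The first claim follows.

The rows and columns of $X$ have $\ell^1$ norm at most $C/\eta$, and squared $\ell^2$ norm at most $C+C\de^2/\eta\le C\de^2/\eta$. This gives the first bound in \eqref{cons}. For the second, the decomposition gives $\|uG\mathbf e_i\|+\|\mathbf e_j^{\mathsf T}Gu'\|\le C\sqrt\eta\,\cN$. Hence $\|uR_{ij}\|_\HS+\|R_{ij}u'\|_\HS\le C\cN$.
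\end{proof}

Fix $x$, and write $\Phi=\Phi_x$. Let $\bff=(f,f')$ be the maximizer, and put $Z=D_\bff G$. Then
\begin{equation}\label{opt}
\Phi=\langle T,f'\rangle=\|Z\|_\HS^2+\Pi(\bff),\qquad\|Z\|_\HS\le\de,\qquad\cE_*(\bff)\le C\eta\de^2.
\end{equation}
Define $\br=(r,r')$ by $r_a=\sum_bX_{ab}(f'_b-f_a)$ and $r'_b=T_b+\sum_aX_{ab}(f_a-f'_b)$.

\begin{lem}\label{maxi}
We have $\|\bff\|_\infty\le C\eta\de^2$, $\|Z\|\le C\de^2$, $\|\br\|^2\le C\de^2/\eta$ and
\[
\|\one_\cG\br\|^2\le8c_0^2\eta^{-2}\cE(\bff)+C\de^3/\eta.
\]
\end{lem}

\begin{proof}
The bound on $\|\br\|$ follows from the Cauchy--Schwarz inequality, \eqref{T} and \eqref{opt}. Half the gradient of $\Pi$ at $\bff$ is
\[
\boldsymbol\pi=\frac{c_0}\eta(f-Sf',f'-Sf)+\frac{\de\eta_*}{\eta^2}\bff.
\]
By Jensen's inequality and \eqref{opt}, $\|\boldsymbol\pi\|^2\le4c_0^2\eta^{-2}\cE(\bff)+2\de^3/\eta\le C\de^2/\eta$. Maximality of $\bff$ means that both components of $\br-\boldsymbol\pi$ lie in $\cF^\perp$. The bound on $\|\one_\cG\br\|$ then follows from \eqref{perp}.

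Put $\phi=\|\bff\|_\infty$. By \eqref{cons} and \eqref{p}, we have $r_a=-w_af_a+O(\de^2)$ and $r'_a=-w_af'_a+O(\de^2)$ for all $a$. Also $\|\boldsymbol\pi\|_\infty\le(2c_0+\de)\phi/\eta$. Hence \eqref{perp} gives, for $a\in\cG$,
\[
w_a\max(|f_a|,|f'_a|)\le(2c_0+C\de)\phi/\eta+C\de^2.
\]
Since $f$ and $f'$ are harmonic on $\cB$, some $a\in\cG$ has $\max(|f_a|,|f'_a|)\ge\phi/2$. For this $a$, the left side is at least $\rho\phi/(4\eta)$. So $\phi\le C\eta\de^2$, and $\|Z\|\le2\phi/\eta\le C\de^2$.
\end{proof}

\subsection{Evolution of $\Phi$}
Keeping $\bff$ fixed, define the Hermitian form
\[
Q(Y,Y')=\sum_{a,b}\big[2g_af'_b-(f_a-f'_b)^2\big]\overline{Y_{ab}}\,Y'_{ab},
\]
so that $\Phi=Q(G,G)-\Pi(\bff)$. Let $Q^+$ be the nonnegative form with kernel $2g_a|f'_b|+(f_a-f'_b)^2$. After a jump, we maximize over $\bff+\bu$. This gives
\begin{gather*}
\nabla_e\Phi=2\re Q(G,J)+Q(J,J)+I_e,\qquad I_e:=\max_{\bu\in\cF^2\setminus\{0\}}\frac{\lambda_e(\bu)^2}{\cN_e(\bu)^2},\\
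\lambda_e(\bu):=\sum_{a,b}\nabla_eX_{ab}\,\big[g_au'_b-(f_a-f'_b)(u_a-u'_b)\big],
\end{gather*}
where $\cN_e$ is the norm $\cN$ after the jump. By \eqref{cons}, $\cN_e=(1+O(\eps))\cN$. Since $\bff$ is a critical point, it may be kept fixed when computing $\partial_t\Phi$. Hence, by \eqref{drift},
\begin{equation}\label{APhi}
\cA\Phi=2\re Q(G,G+G\sigma G)+\sum_e\E'Q(J,J)-(\partial_t\Pi)(\bff)+\sum_e\E'I_e.
\end{equation}
We shall use repeatedly the identity
\begin{equation}\label{leibniz}
D_\bff(GYG)=ZYG+G(f'Y-Yf)G+GYZ.
\end{equation}

\medskip
\noindent\emph{Step 1: the first term of \eqref{APhi} is $O(\de^3/\eta)$.}
We have $|Q(G,G)|\le3\de^2\le\de^3/\eta$. By \eqref{p} and Lemma \ref{maxi},
\[
|\Tr(G^*gG\sigma Gf')|\le\|\sqrt gG\|_\HS^2\|\sigma\|\,\|G\|\,\|f'\|_\infty\le C\de^3/\eta.
\]
Applying the Cauchy--Schwarz inequality in each row, then \eqref{U1} and \eqref{gap}, we get
\[
\|(f'\sigma-\sigma f)G\|_\HS^2\le C\de\sum_{i,j}|\sigma_{ij}|(f'_i-f_j)^2w_j\le C\de^2\eta^{-1}\cE_*(\bff)\le C\de^4.
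\]
So \eqref{leibniz} gives $\|D_\bff(G\sigma G)\|_\HS\le C\de^2/\eta$. Its scalar product with $Z$ is $O(\de^3/\eta)$.

\medskip
\noindent\emph{Step 2: we have}
\begin{equation}\label{second}
\sum_e\E'Q(J,J)=\sum_{i,j}U_{ij}Q(R_{ij},R_{ij})+O(\de^{5/2}/\eta).
\end{equation}
By \eqref{leibniz}, $D_\bff R_{ij}$ is a sum of three matrices of rank at most one:
\begin{equation}\label{three}
D_\bff R_{ij}=Z\mathbf e_i\mathbf e_j^{\mathsf T}G+(f'_i-f_j)G\mathbf e_i\mathbf e_j^{\mathsf T}G+G\mathbf e_i\mathbf e_j^{\mathsf T}Z.
\end{equation}
Put $\beta_{ij}=\eta^{-1}(\|Z\mathbf e_i\|^2+\|Z^*\mathbf e_j\|^2)+\eta^{-2}(f'_i-f_j)^2$. Then $Q^+(R_{ij},R_{ij})\le C(\de^2T_i+\beta_{ij})$. By \eqref{gap}, \eqref{U1}, \eqref{T} and \eqref{opt},
\begin{equation}\label{abs}
\sum_{i,j}(U_{ij}+\one_{i=j})(\de^2T_i+\beta_{ij})\le\frac{C\de^2}\eta,\qquad\text{hence}\qquad\sum_e\E'Q^+(J,J)\le\frac{C\de^2}\eta.
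\end{equation}
The same bound shows that replacing $\Xi$ by $-\Delta$ in the left side of \eqref{second} costs $O(\eps\de^2/\eta)$. It remains to bound $\sum_{i,j}U_{ij}|Q(R_{ij},R_{ji})|$.

The kernel $g_af'_b$ contributes $(G^*gG)_{ij}(Gf'G^*)_{ij}$. We have $|(G^*gG)_{ij}|\le(T_i+T_j)/2$ and, by \eqref{p},
\[
\sum_jU_{ij}|(Gf'G^*)_{ij}|^2\le\frac{C\de}\eta\|f'\|_\infty^2w_i\le C\de^5.
\]
This part therefore sums to at most $C\de^{5/2}\|T\|_1\le C\de^{5/2}/\eta$.

The other part is the scalar product of $D_\bff R_{ij}$ and $D_\bff R_{ji}$, which \eqref{three} expands into nine terms. Seven of them contain a factor $(G^*G)_{ij}$ or $(G^*G)_{ji}$. On an edge this factor is at most $\de/\eta$, so these terms are $O(\de(\beta_{ij}+\beta_{ji}))$. The other two are, up to conjugation, products of an $(i,j)$ or $(j,i)$ entry of $Z^*G$ with such an entry of $ZG^*$. By \eqref{abs} and \eqref{GY}, all nine sum to $O(\de^3/\eta)$. This proves \eqref{second}.

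\medskip
\noindent\emph{Step 3: the main inequality}
\begin{equation}\label{mainineq}
\sum_{i,j}U_{ij}Q(R_{ij},R_{ij})-(\partial_t\Pi)(\bff)\le C\de^3/\eta.
\end{equation}
Introduce
\[
\omega'_i=\sum_aX_{ai}\big[(f_a-f'_i)^2-2g_af'_i\big],\qquad\omega_j=\sum_bX_{jb}(f_j-f'_b)^2.
\]
The definitions give
\begin{align*}
\sum_aX_{ai}(g_a+f_a)&=r'_i+w_if'_i,&\sum_aX_{ai}f_a^2&=\omega'_i+2f'_ir'_i+w_if_i'^2,\\
\sum_bX_{jb}f'_b&=r_j+w_jf_j,&\sum_bX_{jb}f_b'^2&=\omega_j+2f_jr_j+w_jf_j^2.
\end{align*}
Substituting these in $Q(R_{ij},R_{ij})=\sum_{a,b}X_{ai}X_{jb}[2(g_a+f_a)f'_b-f_a^2-f_b'^2]$, we find
\begin{gather*}
Q(R_{ij},R_{ij})=-w_j\omega'_i-w_i\omega_j+P_{ij},\\
P_{ij}:=2r'_ir_j-2(f'_i-f_j)(w_jr'_i-w_ir_j)-w_iw_j(f'_i-f_j)^2.
\end{gather*}
By \eqref{opt}, $\sum_i(\omega_i+\omega'_i)=2\|Z\|_\HS^2-2\Phi=-2\Pi(\bff)$. By \eqref{T} and Lemma \ref{maxi}, $\sum_i(|\omega_i|+|\omega'_i|)\le C\de^2$. So, by \eqref{w}, the terms containing $\omega$ or $\omega'$ contribute $4\rho\Pi(\bff)/\eta+O(\de^3/\eta)$. On the other hand,
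\[
(\partial_t\Pi)(\bff)=\frac{4\rho}\eta\Pi(\bff)-\frac{2\rho c_0}{\eta^2}\cE(\bff).
\]
It is thus enough to prove that $\sum_{i,j}U_{ij}P_{ij}\le-2\rho c_0\eta^{-2}\cE(\bff)+C\de^3/\eta$.

For $(i,j)\notin\cG^2$, discard the last term of $P_{ij}$, which is nonpositive. Schur's test gives $\|U\one_\cB\|\le C\de$. With \eqref{U1}, these pairs contribute at most
\[
C\de\|\br\|^2+C\eta^{-1}\big(\de^2\cE_*(\bff)\big)^{1/2}\|\br\|\le C\de^3/\eta.
\]
For $i,j\in\cG$, both $\eta w_i$ and $\eta w_j$ lie in $[\rho/2,2]$. Young's inequality gives
\[
P_{ij}\le-\frac{\rho^2}{8\eta^2}(f'_i-f_j)^2+\frac{17}\rho(r_i'^2+r_j^2).
\]
The row sums of $U$ are at most $3$. By \eqref{U2} and Lemma \ref{maxi}, these pairs contribute at most
\[
\Big(-\frac{\rho^2}{16}+\frac{408c_0^2}\rho\Big)\frac{\cE(\bff)}{\eta^2}+\frac{C\de^3}\eta.
\]
With $c_0=\rho^2/200$ and $\rho\le1$, the bracket is less than $-2\rho c_0$. This proves \eqref{mainineq}.

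\medskip
\noindent\emph{Step 4: we have $\sum_e\E'I_e\le C\de^4/\eta$.}
Let $\cN(\bu)=1$, and write $\nabla_eX_{ab}=2\re(\overline{G_{ab}}J_{ab})+|J_{ab}|^2$. The part of $\lambda_e(\bu)$ that is linear in $J$ equals
\[
2\re\sum_{i,j\in e}\Xi_{ij}\,(Gu'Y'-YuG)_{ji},\qquad Y=GZ^*,\quad Y'=G^*gG+Z^*G.
\]
Both $Y$ and $Y'$ have Hilbert--Schmidt norm at most $C\de/\eta$. Lemma \ref{split} and the Cauchy--Schwarz inequality give
\[
|(YuG)_{ji}|^2\le C\eta\sum_a|Y_{ja}|^2(X_{ai}+\de^2),
\]
and the right side does not depend on $\bu$. By \eqref{p}, its sum against $\hat U_{ij}$ is at most $C\eta\de^2\|Y\|_\HS^2\le C\de^4/\eta$. The term with $Y'$ is treated symmetrically. By \eqref{Xi}, the linear part thus contributes $O(\de^4/\eta)$.

By \eqref{cons}, the part of $\lambda_e(\bu)$ that is quadratic in $J$ has modulus at most
\[
C\|\Delta\|^2\sum_{i\in e}T_i+C\|\Delta\|\,\|D_\bff J\|_\HS.
\]
By \eqref{T} and \eqref{abs}, it contributes $O(\eps^2\de^2/\eta)$.

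Steps 1--4 prove that $\cA\Phi\le C\de^{5/2}/\eta$.

\medskip
\noindent\emph{Step 5: jumps and quadratic variation.}
By \eqref{cons}, $\sum_b|G_{ab}G_{jb}u'_b|\le C\de\cN(\bu)$ for all $a,j$. Hence $|\langle g,(\nabla_eX)u'\rangle|\le C\eps\de\cN(\bu)$. As $\cN_e=(1+O(\eps))\cN$, the second formula for $\Phi$ gives $|\nabla_e\Phi|\le C\eps$. Next,
\[
(\nabla_e\Phi)^2\le4|Q(G,J)|^2+2|\nabla_e\Phi|\big(Q^+(J,J)+I_e\big).
\]
By \eqref{abs} and Step 4, the last term contributes $O(\eps\de^2/\eta)$ to $\cQ\Phi$. For the first term, \eqref{three} gives
\[
Q(G,R_{ij})=\big(G(2f'G^*gG-Z^*Z)-ZZ^*G\big)_{ji}-(f'_i-f_j)(GZ^*G)_{ji}.
\]
By \eqref{T} and Lemma \ref{maxi}, the matrices $f'G^*gG$, $Z^*Z$ and $ZZ^*$ have Hilbert--Schmidt norm $O(\de^3)$, and $|(GZ^*G)_{ji}|\le C\de^2/\eta$. So \eqref{GY} and \eqref{U1} give $\sum_{i,j}\hat U_{ij}|Q(G,R_{ij})|^2\le C\de^6/\eta$. By \eqref{Xi}, $\cQ\Phi\le C\de^6/\eta$.

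\subsection{Evolution of $L$}
Let $g'$ be the $y$th row of $S$, and put $T'=Xg'$ and $Y=\sqrt gG\sqrt{g'}$. Then $L_{xy}=\|Y\|_\HS^2\le C\de^2$ and $\|\sqrt gR_{ij}\sqrt{g'}\|_\HS^2=T_iT'_j\le C\de^4$. In particular $|\nabla_eL_{xy}|\le C\eps$. By \eqref{drift} and \eqref{Xi},
\[
\cA L_{xy}\le2L_{xy}+2\|Y\|_\HS\|\sqrt gG\|\,\|\sigma\|\,\|G\sqrt{g'}\|_\HS+C\langle T,\hat UT'\rangle.
\]
The first two terms are $O(\de^{5/2}/\eta)$ by \eqref{p}.

For the last term, let $u'$ be the orthogonal projection of $T$ on $\cF$. Then $\langle T,u'\rangle=\|u'\|^2$ and $\cN(0,u')^2\le C\|u'\|^2/\eta$, so $\|u'\|^2\le C\Phi_x/\eta$. By \eqref{perp} and $\|\hat U\one_\cB\|\le C\de$,
\[
\langle T,\hat UT'\rangle\le C(\|u'\|+\de\|T\|)\|T'\|\le C\de^{9/8}\cdot\de/\eta.
\]
Thus $\cA L_{xy}\le C\de^{17/8}/\eta$.

Finally, splitting $(\nabla_eL_{xy})^2$ as in Step 5 and using \eqref{p},
\[
\cQ L_{xy}\le C\sum_{i,j}\hat U_{ij}\big|(G\sqrt{g'}\,Y^*\sqrt gG)_{ji}\big|^2+\frac{C\eps\de^2}\eta\le C\de^2\|Y^*\sqrt gG\|_\HS^2+\frac{C\eps\de^2}\eta\le\frac{C\de^5}\eta.
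\]
This completes the proof of Proposition \ref{key}. \qed

\section{Proofs of Corollary \ref{band} and Theorem \ref{whole}}\label{s4}

\subsection{Band matrices}
Take $\eps=(\log N)^{-A}$. The left side of ii) is at most $Cs_{ij}(\eps\sqrt W)^{2-p}$, so ii) holds if $A'$ is large. The eigenvalues of $S$ are
\[
\hat s(\vartheta)=\prod_{i=1}^d\frac{\sin((2k+1)\vartheta_i/2)}{(2k+1)\sin(\vartheta_i/2)},\qquad\vartheta\in\Big(\frac{2\pi}n\mathbb Z\cap(-\pi,\pi]\Big)^d.
\]
Each factor lies in $[-1/2,1]$, which gives i) for $\kappa\le1/2$. Moreover $1-\hat s(\vartheta)\ge C^{-1}\min(1,k^2|\vartheta|^2)$, and $N^{-1}\sum_\vartheta\hat s(\vartheta)^2=1/W$. From $(1+\eta)S(1+\eta-S)^{-1}=S+S^2(1+\eta-S)^{-1}$, we get
\[
K(\eta)\le\frac CW+\frac CN\sum_{|\vartheta|\le1/k}\frac1{\eta+k^2|\vartheta|^2}\le\frac C{N\eta}+
\begin{cases}C/(W\sqrt\eta)&\text{if }d=1,\\ C(\log N)/W&\text{if }d\ge2.\end{cases}
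\]
For large $A'$, iii) therefore holds with $\eta_*=(\log N)^{A'-1}/\min(N,W^2)$ if $d=1$, and with $\eta_*=(\log N)^{A'-1}/N$ if $d\ge2$. Theorem \ref{main} gives the corollary. \qed

\subsection{The whole spectrum}
Choose $\tau>0$ with $c+5\tau<\mu$ and $p(\mu/2-\tau)>1+\mu$. Let $H'$ keep the entries with $|a_{ij}|\le N^\tau$, and let $H''$ keep those with $N^\tau<|a_{ij}|\le N^{\mu/2-\tau}$. Both matrices are centered, and $H=H'+H''$ with probability tending to one.

The entries of $H''$ are $O(N^{-\tau})$. Since $p>4$, the variances in each of its rows sum to $O(N^{-2\tau})$. By \eqref{bernstein}, w.o.p.\ $\|H''\|\prec N^{-\tau}$ and $\|H'\|\le C\ell$.

For each $I$ with $|I|\le N^c$, fix a $1/4$-net of the unit vectors supported on $I$. Altogether we need at most $\exp(CN^c\log N)$ vectors. The norm of a Hermitian matrix indexed by $I$ is at most twice the largest modulus of its quadratic form on the net.

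a) For a unit vector $x$, Hoeffding's inequality gives
\[
\mathbb P(|\langle x,H'x\rangle|>t)\le2\exp(-t^2N^{\mu-2\tau}/C).
\]
A union bound over the nets proves the claim.

b) Fix $\eta\in(0,1)$, and put $G'=(H'-z)^{-1}$ and $b=N^\tau/\sqrt W$. Conjugation by a diagonal matrix of signs preserves the law of $H'$, so $\E G'$ is diagonal. The entries of $H'$ are bounded by $b\to0$, and the variances in each row sum to $1+o(1)$. Wigner's moment computation then shows that the mean spectral measure of $H'$ at $\mathbf e_a$ tends to the semicircle law, uniformly in $a$. Hence $\|\E G'\|\le2$ for large $N$, uniformly in $E$.

For a unit vector $x$, put $F=\im\langle x,G'x\rangle$, $\phi=G'x$ and $\psi=G'^*x$. By the resolvent expansion, resampling the entry $\{i,j\}$ changes $F$ by at most
\[
Cb(|\phi_i\psi_j|+|\phi_j\psi_i|)+C_\eta b^2(|\phi_i\psi_i|+|\phi_j\psi_j|).
\]
The squares of these changes sum to at most $C_\eta(b^2+Wb^4)\le C_\eta N^{4\tau-\mu}$. By \eqref{blm}, $\mathbb P(F>3)\le\exp(-N^{\mu-4\tau}/C_\eta)$.

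Take a union bound over the nets and over $E\in\eta\mathbb Z\cap[-N,N]$, and use $\|G-G'\|\le\eta^{-2}\|H''\|$. With probability tending to one, $\|(\im G)_{II}\|\le7$ for all these $I$ and $E$. If $\mathbf v$ is a unit eigenvector whose eigenvalue is within $\eta$ of $E$, then $\im G\ge\mathbf v\mathbf v^*/(2\eta)$. Therefore $\sum_{i\in I}|v_i|^2\le14\eta$. Since $\eta$ is arbitrary, b) follows. \qed

\section{Appendix: concentration inequalities}

Let $(M_t)$ be a martingale in discrete or continuous time, started at $0$, with jumps bounded by $b$ and predictable quadratic variation bounded by $v$. Freedman's inequality \cite{Fr,vdG} implies that w.o.p.
\begin{equation}\label{freedman}
\sup_t|M_t|\le C\ell(\sqrt v+b).
\end{equation}

Let $Y_e$ be independent Hermitian matrices of size at most $N$, with $\|Y_e\|\le b$. The matrix Chernoff and Bernstein inequalities \cite{Tr} imply that w.o.p.
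\begin{align}
\Big\|\sum Y_e\Big\|&\le2\Big\|\sum\E Y_e\Big\|+C\ell b&&\text{if all }Y_e\ge0,\label{chernoff}\\
\Big\|\sum Y_e\Big\|&\le C\ell\Big(\Big\|\sum\E Y_e^2\Big\|^{1/2}+b\Big)&&\text{if all }\E Y_e=0.\label{bernstein}
\end{align}

Let $F$ be a real function of independent variables, and let $F_e$ be its value after the $e$th variable is resampled. If $\sum_e(F-F_e)^2\le v$ almost surely, then by \cite{BLM},
\begin{equation}\label{blm}
\mathbb P(F>\E F+t)\le e^{-t^2/(4v)}.
\end{equation}

\end{document}
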